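# Quasi-long-range order in the ground state of a three-dimensional Bragg glass

Claude

*Autonomous unpublished manuscript*

***Summary.*** We study the ground state of a three-dimensional elastic medium pinned by a periodic potential with independent random phases. Nattermann [19] and Giamarchi and Le Doussal [10] predicted that order in such a medium decays like a power of the distance. We prove this for the discrete Gaussian model on a random substrate, at all sufficiently small wave numbers. We also obtain a central limit theorem for the displacement, and show that its maximum on a torus of side $L$ is of order $\ln L$.

## 1 Introduction

Let $L\ge4$ and let $\mathbb T:=(\mathbb Z/L\mathbb Z)^3$ be the nearest-neighbour torus. Each site $x$ carries a phase $a_x$, the phases being independent and uniform on $[0,1)$. A configuration is a function $\phi$ on $\mathbb T$ with $\phi_x\in a_x+\mathbb Z$ for all $x$. Its energy is $\frac12\mathcal E(\phi)$, where
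$$\mathcal E(\phi,\psi):=\sum_{\{x,y\}:\,x\sim y}(\phi_x-\phi_y)(\psi_x-\psi_y),\qquad \mathcal E(\phi):=\mathcal E(\phi,\phi).$$
This is the discrete Gaussian model on a random substrate (see [22]). It describes an elastic medium whose displacement at each site must lie in a well of a randomly shifted periodic potential. Almost surely, the configuration $\phi$ of least energy is unique up to an integer constant. We call
$$h:=\phi-L^{-3}\sum_x\phi_x$$
the *ground state*, and we are interested in the correlation $\mathbf E[e^{iK(h_x-h_0)}]$.

Larkin [13] argued that any pinning destroys long-range order below four dimensions. His perturbative computation gives exponential decay in dimension three. Villain and Fernandez [23], Nattermann [19], Korshunov [12] and Giamarchi and Le Doussal [10] found that periodicity changes the answer: the mean square displacement should be logarithmic, and the correlation should decay only like a power. This phase is called the Bragg glass. Its ground states were studied numerically in [18], and non-Gaussian corrections to the exponent were computed in an expansion around dimension four in [8]. There are rigorous results on surfaces in non-periodic random media [4, 5], and on delocalization over a random substrate in dimension two [9]. We know of no proof of the power-law decay in a three-dimensional model with independent phases. The following theorem gives one. We write $|x|$ for the Euclidean distance from $x$ to $0$ in $\mathbb T$, and $V(x):=\mathbf E[(h_x-h_0)^2]$.

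**Theorem 1.1** *There are $K_0,c,C\in(0,\infty)$ such that the following holds for all $L\ge 4$, $x\in\mathbb T\setminus\{0\}$ and $K\in[-K_0,K_0]$.*

*(i) We have*
$$(1+|x|)^{-CK^2}\le \mathbf E\big[e^{iK(h_x-h_0)}\big]\le(1+|x|)^{-cK^2}.\tag{1.1}$$
*More precisely, $c\ln(1+|x|)\le V(x)\le C\ln(1+|x|)$, and for $\zeta=iK$ as well as $\zeta=K$,*
$$\Big|\ln\mathbf E\big[e^{\zeta(h_x-h_0)}\big]-\frac{\zeta^2}2V(x)\Big|\le C|K|^3V(x).\tag{1.2}$$

*(ii) The order parameter $M_K:=L^{-3}\sum_ye^{iKh_y}$ satisfies*
$$L^{-CK^2}\le\mathbf E[M_K]\le L^{-cK^2},\qquad \mathrm{Var}(M_K)\le CK^2\,\mathbf E[M_K]^2.$$

*(iii) With probability at least $1-CL^{-c}$, we have $c\ln L\le\max_yh_y\le C\ln L$.*

**Remark 1.** By (ii), the intensity $L^3\mathbf E|M_K|^2$ diverges like a power of $L$ for small $K$, and this is not an effect of rare samples. Taking $\zeta=it/\sqrt{V(x)}$ in (1.2) shows that $(h_x-h_0)/\sqrt{V(x)}$ converges in law to a standard Gaussian variable as $|x|\to\infty$.

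**Remark 2.** Some restriction on $K$ is necessary, since the correlation vanishes at $K=2\pi$. For $K=2\pi/q$, it is the spin correlation of the vortex-free XY model with infinitely strong random $q$-fold anisotropy, which therefore has quasi-long-range order for all large $q$. We do not determine the best $K_0$, and we do not show that the two exponents in (1.1) can be taken equal. Positive temperature is not treated.

The proof has three parts. For a translation-invariant field $X$ on $\mathbb T$, let
$$\rho_X(k):=L^{-3}\,\mathbf E\Big|\sum_xX_xe^{ik\cdot x}\Big|^2,\qquad k\in\tfrac{2\pi}L\mathbb Z^3\cap[-\pi,\pi)^3 .$$
We first need the order of the covariance.

**Proposition 1.2** *For all $k\neq0$, we have $c|k|^{-3}\le\rho_h(k)\le C|k|^{-3}$.*

A variance does not control a characteristic function at a fixed $K$. The additional input is convexity. Let $\Lambda$ be the projection of $\mathbb Z^{\mathbb T}$ onto the functions of sum zero. The projection of $a$ is uniform modulo $\Lambda$, and $h$ is its shortest representative for the norm $\mathcal E^{1/2}$. Hence *$h$ is uniform on the Voronoi cell of $\Lambda$*, a symmetric convex body.

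For $\ell\ge2$, we call a real field $X$ on $\mathbb T$ *$\ell$-admissible* if $\sum_xX_x=0$, its law is translation invariant, log-concave and compactly supported, and
$$\rho_X(k)\le|k|^{-3}\min(1,\ell|k|)\qquad\text{for all }k\ne0.\tag{1.3}$$
The two main steps show that every such field is nearly Gaussian on the exponential scale.

**Proposition 1.3** *If $X$ is $\ell$-admissible and $|K|\le c$, then*
$$\mathbf E[e^{iKX_0}]=\exp\Big(-\frac{K^2}2\mathbf E[X_0^2]+O(|K|^3\ln\ell)\Big),$$
*and $\mathrm{Var}\big(L^{-3}\sum_xe^{iKX_x}\big)\le CK^2\,|\mathbf E[e^{iKX_0}]|^2$.*

**Proposition 1.4** *If $X$ is $\ell$-admissible and $\lambda\in[-c,c]$, then*
$$\mathbf E[e^{\lambda X_0}]=\exp\Big(\frac{\lambda^2}2\mathbf E[X_0^2]+O(|\lambda|^3\ln\ell)\Big).$$

To prove them, we regard the averages of $X$ over dyadic cubes as a branching random walk with dependent steps. The Poincaré inequality of Lee and Vempala [15] takes the place of independence.

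Section 2 sets up this tree. Propositions 1.2, 1.3 and 1.4 are proved in Sections 3, 4 and 5, and the theorem in Section 6. An estimate on loop-erased walks is deferred to Appendix A.

The letters $c,C$ stand for positive universal constants that may change from line to line. The constants implicit in $O(\cdot)$ and $\asymp$ are universal too. For complex $Z$, $\mathrm{Var}(Z):=\mathbf E|Z-\mathbf EZ|^2$. The trace, Hilbert–Schmidt and operator norms of a matrix are $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$.

## 2 Log-concave fields on a tree

### 2.1 Log-concave vectors

A random vector is log-concave if it has a log-concave density on some affine subspace. This property is preserved by linear maps and by exponential tilts. By Borell's lemma [3], a real log-concave variable satisfies
$$\mathbf E[(\xi-\mathbf E\xi)^4]\le C\,\mathrm{Var}(\xi)^2.\tag{2.1}$$
Lee and Vempala [15] proved that the Cheeger constant of a log-concave vector $W$, in any dimension, is at least $c\|\mathrm{Cov}(W)\|_2^{-1/2}$. By Cheeger's inequality, for every smooth complex function $F$,
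$$\mathrm{Var}\,F(W)\le C\,\|\mathrm{Cov}(W)\|_2\ \mathbf E|\nabla F(W)|^2,\tag{2.2}$$
where the gradient is taken within the subspace that carries $W$.

The next lemma bounds the effect of a tilt on a covariance matrix. The third-moment matrix in its proof is the one used by Eldan [7].

**Lemma 2.1** *Let $(\xi,W)\in\mathbb R\times\mathbb R^N$ be bounded and log-concave, with $\mathrm{Var}(\xi)\le s^2$. Let $\Sigma_t$ be the covariance of $W$ under the law $\mathbf P_t\propto e^{t\xi}\,\mathbf P$. If $|t|s\le c$, then*
$$\ln\mathbf E[e^{t\xi}]=t\,\mathbf E\xi+\frac{t^2}2\mathrm{Var}(\xi)+O(|t|^3s^3),\tag{2.3}$$
*and for every symmetric matrix $\Sigma$,*
$$\|\Sigma_t-\Sigma\|_1\le e^{C|t|s}\Big(\|\Sigma_0-\Sigma\|_1+C|t|s\,N^{1/4}\|\Sigma\|_2\Big).\tag{2.4}$$

*Proof.* A bar denotes centering under $\mathbf P_t$. The derivative of $\mathrm{Var}_t(\xi)$ is $\mathbf E_t[\bar\xi^3]$, which is $O(\mathrm{Var}_t(\xi)^{3/2})$ by (2.1). Hence $\mathrm{Var}_t(\xi)\le4s^2$ for $|t|s\le c$, and Taylor's formula gives (2.3).

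Let $U:=\Sigma_t^{-1/2}\bar W$, an isotropic vector in the range of $\Sigma_t$, and let $H:=\mathbf E_t[\bar\xi\,UU^{\top}]$. Then $\frac d{dt}\Sigma_t=\Sigma_t^{1/2}H\Sigma_t^{1/2}$. Cauchy–Schwarz and (2.1) give $\|H\|_\infty\le Cs$. By (2.2),
$$\|H\|_2^2=\mathbf E_t\big[\bar\xi\,\langle HU,U\rangle\big]\le2s\,\mathrm{Var}_t(\langle HU,U\rangle)^{1/2}\le Cs\,N^{1/4}\|H\|_2 .$$
Splitting $H$ into its positive and negative parts, we get
$$\Big\|\frac{d\Sigma_t}{dt}\Big\|_1\le\mathrm{tr}(\Sigma_t|H|)\le\|\Sigma\|_2\|H\|_2+\|\Sigma_t-\Sigma\|_1\|H\|_\infty .$$
Gronwall's lemma yields (2.4). $\square$

### 2.2 The tree of cubes

Let $X$ be $\ell$-admissible; in particular it is centered. Define $n$ by $2^n\le L<2^{n+1}$, and let $Q:=\{0,\dots,2^n-1\}^3\subset\mathbb T$. For $0\le j\le n$, let $\mathcal B_j$ be the partition of $Q$ into dyadic cubes of side $2^j$. A cube of $\mathcal B_{j+1}$ has eight children in $\mathcal B_j$, and $\hat b$ denotes the parent of $b$. We write $X_b$ for the average of $X$ over $b$, and
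$$Y_b:=X_b-X_{\hat b}.$$
The variables $Y_b$ sum to zero over any eight siblings, and $X_x=X_Q+\sum_{b\ni x,\,b\ne Q}Y_b$ for $x\in Q$.

For $B\in\mathcal B_m$ and $j<m$, let $Y_{B,j}:=(Y_b:b\in\mathcal B_j,\,b\subset B)$. By translation invariance, its covariance matrix $\Sigma_{m,j}$ does not depend on $B$. Put
$$\sigma_j^2:=\tfrac18\mathrm{tr}\,\Sigma_{j+1,j},\qquad s_j^2:=\min(1,\ell2^{-j}).$$
The orthogonality of the Haar expansion in $Q$, and a direct summation, give
$$\mathbf E[X_0^2]=\mathbf E[X_Q^2]+\sum_{j<n}\sigma_j^2,\qquad\sum_{j\ge0}s_j\le C\ln\ell .\tag{2.5}$$

**Lemma 2.2** *We have $\mathbf E[X_Q^2]\le C$ and $\|\Sigma_{m,j}\|_2\le Cs_j^2\,8^{(m-j)/2}$. In particular, $\mathbf E[Y_b^2]\le Cs_j^2$ for $b\in\mathcal B_j$.*

*Proof.* For real $g$, the variance of $\sum_xg(x)X_x$ is $L^{-3}\sum_{k\ne0}\rho_X(k)|\hat g(k)|^2$. Since $|k|\ge2\pi/L$, Parseval's identity gives $\mathbf E[X_Q^2]\le8^{-n}\max\rho_X\le C$.

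Let $N:=8^{m-j}$ and $t\in\mathbb R^N$. As $Y_b$ is the mean of $X_b-X_{b'}$ over the children $b'$ of $\hat b$, we have $\sum_bt_bY_b=\sum_xg(x)X_x$ with
$$g=\sum_{v\in\{-1,0,1\}^3}\big(g_v-g_v(\cdot-2^jv)\big),$$
where $g_v$ equals $8^{-j-1}t_b$ or $0$ on each cube $b\subset B$, and vanishes outside $B$. Therefore
$$|\hat g(k)|^2\le C\min(1,2^j|k|)^2\sum_v|\hat g_v(k)|^2,\qquad L^{-3}\sum_k|\hat g_v(k)|^2\le8^{-j}|t|^2 ,$$
and $|\hat g_v|\le1$ when $t$ is a coordinate vector.

Write $\Sigma_{m,j}=\sum_{i\ge0}\Sigma^{(i)}$, where $\Sigma^{(i)}\geq 0$ is the contribution of the shell $2^{2-i}<|k|\le2^{3-i}$. This shell has at most $CL^38^{-i}$ points, and $\rho_X\le C8^is_i^2$ on it. We obtain
$$\|\Sigma^{(i)}\|_\infty\le Cs_i^2\,8^{i-j}\min(1,4^{j-i}),\qquad \mathrm{tr}\,\Sigma^{(i)}\le CNs_i^2\,4^{j-i}.$$
For $i\le j$ we have $s_i^2\le2^{j-i}s_j^2$, so that $\|\Sigma^{(i)}\|_2\le\sqrt N\|\Sigma^{(i)}\|_\infty\le C\sqrt Ns_j^24^{i-j}$. For $i>j$,
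$$\|\Sigma^{(i)}\|_2\le\big(\|\Sigma^{(i)}\|_\infty\mathrm{tr}\,\Sigma^{(i)}\big)^{1/2}\le C\sqrt N\,s_j^2\,2^{(j-i)/2}.$$
It remains to sum over $i$. $\square$

**Lemma 2.3** *Let $B\in\mathcal B_m$ and let $F$ be a smooth function of $(Y_b)_{b\subsetneq B}$, with partial derivatives $\partial_bF$. For any random variables $(\theta_b)$,*
$$\mathrm{Var}(F)\le C\sum_{p=1}^m4^p\sum_{b\in\mathcal B_{m-p},\,b\subset B}\mathbf E\big|\partial_bF-\theta_{\hat b}\big|^2 .$$

*Proof.* Consider the log-concave vector $W:=(2^{-p}Y_{B,m-p})_{1\le p\le m}$. The Hilbert–Schmidt norm of a positive semidefinite block matrix is at most the sum of those of its diagonal blocks. Hence $\|\mathrm{Cov}(W)\|_2\le C\sum_p4^{-p}8^{p/2}\le C$. Now apply (2.2). A vector that is constant on each family of siblings is orthogonal to the subspace carrying $W$, so it may be subtracted from the gradient. $\square$

## 3 The covariance of the ground state

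This section proves Proposition 1.2. We express the covariance of $h$ through the cycles erased by a simple random walk. A relation with loop-erased walks is known in physics for the depinning transition of the driven medium [24].

### 3.1 Spanning trees

Orient each edge $e=(e^-,e^+)$ of $\mathbb T$, and put $\partial e:=\mathbf 1_{e^+}-\mathbf 1_{e^-}$ and $\nabla_e\psi:=\psi_{e^+}-\psi_{e^-}$. Let $\Delta$ be the Laplacian, normalized by $\mathcal E(u,\psi)=\langle-\Delta u,\psi\rangle$. Fix rationally independent numbers $(\alpha_e)$, and write $\alpha(P)$ for their signed sum along an oriented path $P$. For a spanning tree $T$ and $e\notin T$, let $\gamma_{T,e}$ be the cycle of $T+e$, oriented along $e$, and let $\varepsilon_e(T):=\mathrm{sign}\,\alpha(\gamma_{T,e})$.

The next lemma combines the description of the Voronoi cell in [1] with the classical tiling of a zonotope [21, 2]. We include the short proof.

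**Lemma 3.1** *Let $T$ be a uniform spanning tree and let $(U_e)$ be independent uniform variables on $[-\frac12,\frac12]$, independent of $T$. Then $-\Delta h$ has the law of*
$$\sum_{e\in T}U_e\,\partial e+\frac12\sum_{e\notin T}\varepsilon_e(T)\,\partial e .$$

*Proof.* The image of the Voronoi cell under $-\Delta$ is the set of $f$ of sum zero such that $2\langle f,\psi\rangle\le\mathcal E(\psi)$ for all integer-valued $\psi$. Taking indicator functions and integrating over level sets, we get $2\langle f,\psi\rangle\le\sum_e|\nabla_e\psi|$ for all real $\psi$. The converse holds because $|m|\le m^2$ for integers. By comparing support functions, we see that $-\Delta h$ is uniform on
$$\mathcal Z:=\Big\{\sum_et_e\,\partial e:\ |t_e|\le\tfrac12\Big\}.$$

For $f\in\mathcal Z$, maximize $\sum_e\alpha_et_e$ over the vectors $t$ that represent $f$. At an extreme maximizer, the edges with $|t_e|<\frac12$ contain no cycle. For almost every $f$, they therefore form a spanning tree $T$. Any other representative is $t'=t+\sum_{e\notin T}(t'_e-t_e)\gamma_{T,e}$. Hence such a $t$ is a maximizer if and only if $t_e=\varepsilon_e(T)/2$ for all $e\notin T$, and it is then the only one.

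Thus $\mathcal Z$ is tiled by one parallelepiped for each $T$. These have equal volumes, since $(\partial e)_{e\in T}$ is a basis of the lattice of integer functions of sum zero. $\square$

A *cycle* $\gamma$ is now an unoriented simple cycle of $\mathbb T$ of length at least $3$. Let $\tau(\cdot)$ count spanning trees, let $\mathbb T/\gamma$ be the graph with $\gamma$ contracted to a point, and set
$$w(\gamma):=\frac{\tau(\mathbb T/\gamma)}{\tau(\mathbb T)},\qquad\mathcal E_\gamma(\psi):=\min\{\mathcal E(u):u=\psi\text{ on }\gamma\}.$$
Let $H_\gamma(z,y)$ be the probability that a walk from $z$ first meets $\gamma$ at $y$. Harmonic extension gives
$$\mathcal E_\gamma(\psi)=\sum_{\{x,y\}\subset\gamma}\kappa_\gamma(x,y)(\psi_x-\psi_y)^2,\qquad\kappa_\gamma(x,y):=\sum_{z\sim x}H_\gamma(z,y).\tag{3.1}$$
Deleting an edge $e$ from the cycle of a connected unicyclic spanning subgraph shows that
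$$\sum_{\gamma\ni e}w(\gamma)=\mathbf P(e\notin T).\tag{3.2}$$

**Lemma 3.2** *For every real $\psi$,*
$$\mathbf E\big[\mathcal E(h,\psi)^2\big]=\frac1{12}\mathcal E(\psi)+\frac16\sum_\gamma w(\gamma)\,\mathcal E_\gamma(\psi).$$

*Proof.* By Lemma 3.1, the left-hand side equals
$$\sum_e\Big(\frac{\mathbf P(e\in T)}{12}+\frac{\mathbf P(e\notin T)}4\Big)(\nabla_e\psi)^2+\frac1{4\tau(\mathbb T)}\sum_T\ \sum_{e\ne e'\notin T}\varepsilon_e\varepsilon_{e'}\,\nabla_e\psi\,\nabla_{e'}\psi ,\tag{3.3}$$
where the pairs $(e,e')$ are ordered. We group the last sum according to $G:=T+e+e'$.

If $G$ has two edge-disjoint cycles, then $e$ runs over one of them and $e'$ over the other. The increments of $\psi$ around a cycle sum to zero, so $G$ contributes nothing.

Otherwise $G$ contains three internally disjoint paths $P_1,P_2,P_3$ from a vertex $x$ to a vertex $y$. Orient their edges from $x$ to $y$. If $e\in P_i$, $e'\in P_j$ and $\{i,j,l\}=\{1,2,3\}$, then $\varepsilon_e$ is the sign of $\alpha(P_i)-\alpha(P_l)$. So $\varepsilon_e\varepsilon_{e'}=-1$ exactly when $\alpha(P_l)$ is the median of the three values. The increments along each path sum to $\psi_y-\psi_x$, and $G$ contributes $(4-2)(\psi_x-\psi_y)^2$. The last term of (3.3) is thus
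$$\frac12\sum_{\{x,y\}}\Theta(x,y)(\psi_x-\psi_y)^2,$$
where $\tau(\mathbb T)\Theta(x,y)$ counts the graphs $G$ of this second type with branch points $x,y$.

Such a graph has three cycles. Choose one, $\gamma$, and delete its edges together with the first edge $\{x,z\}$ of the remaining path. What is left is a spanning forest rooted at the vertices of $\gamma$, in which $z$ lies in the tree of $y$. This operation is reversible. By Wilson's algorithm (see [14]), there are $\tau(\mathbb T/\gamma)H_\gamma(z,y)$ such forests. Therefore
$$3\Theta(x,y)=\sum_{\gamma\ni x,y}w(\gamma)\big(\kappa_\gamma(x,y)-\mathbf 1_{\{\{x,y\}\text{ is an edge of }\gamma\}}\big).$$
Insert this in (3.3), and use (3.1), (3.2) and $\frac14-\frac16=\frac1{12}$. $\square$

### 3.2 Erased cycles

Let $q>0$. Start a walk at a uniform point of $\mathbb T$. At each step it jumps to each neighbour with probability $1/(6+q)$, and dies otherwise. Erase its loops as they appear, and let $\mathcal N_q(\gamma)$ be the mean number of times that $\gamma$ is erased, in either direction. The following is a version of the cycle formula of Qian and Qian [20].

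**Lemma 3.3** *We have $\frac12qL^3\mathcal N_q(\gamma)\le w(\gamma)$, with convergence as $q\to0$.*

*Proof.* Let $g:=(q-\Delta)^{-1}$. Decompose the walk at its last visits to the points of a self-avoiding path $\eta$ issued from its starting point (see [14], Chapter 9). This shows that the mean number of times at which the loop erasure equals $\eta$ is $(6+q)\det g|_\eta$.

Fix an orientation of $\gamma$. To erase $\gamma$, the loop erasure must consist of a path $\eta'$ stopped on hitting $\gamma$, followed by the rest of $\gamma$, and the next step must close the cycle. The mean number of such times is $\det g|_{\eta'\cup\gamma}$. By the Schur complement formula, this is $\det g|_\gamma$ times the probability that the walk stopped on hitting $\gamma$ has loop erasure $\eta'$. Summing over $\eta'$ gives
$$\mathcal N_q(\gamma)=2\det g|_\gamma\cdot\mathbf P(\text{the walk hits }\gamma).$$

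Let $\mathbb T_q$ be $\mathbb T$ with an extra vertex $o$, joined to every site by an edge of conductance $q$. The last probability is $\mathscr C/(qL^3)$, where $\mathscr C$ is the effective conductance between $\gamma$ and $o$. Counting trees with their weights, Kirchhoff's theorems give
$$\det g|_\gamma=\frac{\tau(\mathbb T_q/(\gamma\cup o))}{\tau(\mathbb T_q)},\qquad\mathscr C=\frac{\tau(\mathbb T_q/\gamma)}{\tau(\mathbb T_q/(\gamma\cup o))}.$$
Thus $\frac12qL^3\mathcal N_q(\gamma)=\tau(\mathbb T_q/\gamma)/\tau(\mathbb T_q)$. Contracting the edges of $\gamma$ one at a time writes this ratio as a product of effective resistances. By Rayleigh monotonicity, it increases to $w(\gamma)$ as $q\downarrow0$. $\square$

In the next lemma and in the upper bound that follows, balls and diameters refer to the graph distance. Let $\nu_r(\gamma)$ be the least number of balls of radius $r$ that cover $\gamma$.

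**Lemma 3.4** *For every integer $r\ge1$,*
$$\sum_{\gamma:\ \mathrm{diam}\,\gamma>4r}w(\gamma)\,\nu_r(\gamma)\le CL^3r^{-2}.$$

*Proof.* Cut the walk each time it reaches distance $r$ from the previous cutting point. An unkilled walk needs a mean time at least $cr^2$ to do so. The number $J$ of pieces therefore satisfies $\limsup_{q\to0}q\,\mathbf E[J]\le Cr^{-2}$.

At any time, the loop erasure consists of steps of the walk in chronological order. An erased cycle consists of a terminal run of these steps and the current step. Suppose that they come from $j$ pieces. Then $\nu_r(\gamma)\le j$, and $j\ge3$ if $\mathrm{diam}\,\gamma>4r$. The $j-2$ intermediate pieces are finished and lose all their remaining steps, so they take no part in later cycles.

Since $j\le3(j-2)$ for $j\geq3$, the sum of $\nu_r$ over all erased cycles of diameter greater than $4r$ is at most $3J$. We conclude with Lemma 3.3. $\square$

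### 3.3 Proof of Proposition 1.2

Let $\psi_k(x):=e^{ik\cdot x}$, so that $-\Delta\psi_k=\omega(k)\psi_k$ with $\omega(k)\asymp|k|^2$. We have to show that $\Gamma(k):=\omega(k)^2\rho_h(k)\asymp|k|$. Lemma 3.2, applied to the real and imaginary parts of $\psi_k$, gives
$$\Gamma(k)=\frac{\omega(k)}{12}+\frac1{6L^3}\sum_\gamma w(\gamma)\,\mathcal E_\gamma(\psi_k).\tag{3.4}$$

*Upper bound.* Let $r_0$ be the largest power of $2$ not exceeding $\max(1,1/|k|)$, and put $\varphi_r:=(1-\mathrm{dist}(\cdot,\gamma)/r)_+$. If $\mathrm{diam}\,\gamma\le8r$ and $x\in\gamma$, the test function $\psi_k(x)+\varphi_r(\psi_k-\psi_k(x))$ shows that $\mathcal E_\gamma(\psi_k)\le C|k|^2r^3$. For any $\gamma$, the test function $\varphi_{r_0}\psi_k$ shows that $\mathcal E_\gamma(\psi_k)\le Cr_0\,\nu_{r_0}(\gamma)$.

We use (3.2) for the cycles of diameter at most $4$. We use Lemma 3.4 for the diameters in $(4r,8r]$, with $r<r_0$ a power of $2$, and for those above $4r_0$. This yields
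$$\Gamma(k)\le C|k|^2+C\sum_{r<r_0}|k|^2r+\frac C{r_0}\le C|k| .$$

*Lower bound.* Let $\epsilon,R,s_0$ be as in Lemma A.1, and let $s:=1/(4R|k|)$. If $s$ is bounded by a constant, the first term of (3.4) suffices. We may thus assume that $s$ is large. Note that $Rs\le L/20$.

Call a cycle *thick* if it lies in a Euclidean ball of radius $Rs$ and, seen as a subset of $\mathbb Z^3$, has capacity at least $\epsilon s$. With $q=s^{-2}$, the killed walk survives $R^3s^2$ steps with probability at least $c$. Lemmas A.1 and 3.3 give
$$\sum_{\gamma\text{ thick}}w(\gamma)\ge cL^3s^{-2}.\tag{3.5}$$

Let $\gamma$ be thick. Let $u=(u_1,u_2,u_3)$ be the harmonic extension to $\mathbb T$ of the three coordinate functions on $\gamma$, and $\bar u$ its average over the cube of side $6Rs$ concentric with the ball. Let $\varphi$ be a $C/(Rs)$-Lipschitz cutoff, equal to $1$ on the ball and to $0$ outside the doubled ball. The Poincaré inequality in the cube gives $\mathcal E(\varphi(u_i-\bar u_i))\le C\mathcal E(u_i)$. By (3.1) and (A.1),
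$$\sum_{\{x,y\}\subset\gamma}\kappa_\gamma(x,y)|x-y|^2=\sum_i\mathcal E(u_i)\ge c\sum_{x\in\gamma}e_\gamma(x)|x-\bar u|^2\ge cs^3 .\tag{3.6}$$
The last inequality holds because the equilibrium measure $e_\gamma$ has mass at least $\epsilon s$, of which a ball of radius $\delta s$ carries at most $C\delta s$.

Set $D(y-x):=\sum_{\gamma\ni x,y}w(\gamma)\kappa_\gamma(x,y)\ge0$. By (3.5) and (3.6), $\sum_{|z|\le2Rs}D(z)|z|^2\ge cs$. Since $D$ has the symmetries of the cube and $2Rs|k|=\frac12$,
$$\Gamma(k)\ge\frac16\sum_{|z|\le2Rs}D(z)(1-\cos k\cdot z)\ge c|k|^2s\ge c|k|.\qquad\square$$

## 4 The characteristic function

Let $X$ be $\ell$-admissible. In this section $\chi(y)$ is either $e^{iy}$ or $1/\cosh y$; the second choice will serve for the maximum. In both cases $|\chi|\le1$, $\chi(0)=1$, $\chi''(0)=-1$, and the first three derivatives are bounded. Define $Z_b:=1$ for $b\in\mathcal B_0$, and
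$$Z_B:=\frac18\sum_{b:\ \hat b=B}\chi(KY_b)\,Z_b .\tag{4.1}$$
With independent weights this would be a multiplicative cascade, as in Kahane and Peyrière [11] or, for complex weights, Derrida, Evans and Speer [6]. For $B\in\mathcal B_m$, the numbers $z_m:=\mathbf E[Z_B]$ and $v_m:=\mathrm{Var}(Z_B)$ do not depend on $B$.

**Lemma 4.1** *If $|K|\le c$, then $v_n\le CK^4|z_n|^2$ and*
$$z_n=\exp\Big(-\frac{K^2}2\sum_{j<n}\sigma_j^2+O(|K|^3\ln\ell)\Big).$$

*Proof.* Let $B\in\mathcal B_m$ and $b\in\mathcal B_{m-p}$ with $b\subsetneq B$. Iterating (4.1), we find
$$\partial_bZ_B=8^{-p}K\,\Pi_{\hat b}\,\chi'(KY_b)Z_b,\qquad\Pi_{\hat b}:=\prod_{\hat b\subset b'\subsetneq B}\chi(KY_{b'}).$$
We apply Lemma 2.3 with $\theta_{\hat b}:=8^{-p}K\Pi_{\hat b}\chi'(0)z_{m-p}$. We have $|\Pi_{\hat b}|\le1$ and
$$|\chi'(KY_b)Z_b-\chi'(0)z_{m-p}|\le C|Z_b-z_{m-p}|+C|KY_b|\,|z_{m-p}| .$$
There are $8^p$ such cubes $b$, and $4^p\cdot8^p\cdot8^{-2p}=2^{-p}$. Hence, for some constant $C_0$,
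$$v_m\le C_0K^2\sum_{p=1}^m2^{-p}\big(v_{m-p}+K^2|z_{m-p}|^2\big).\tag{4.2}$$

We prove by induction on $m$ that
$$v_m\le6C_0K^4|z_m|^2,\tag{4.3}$$
which is clear for $m=0$. Let us first draw a consequence of (4.3). If $m<n$ and $b$ runs over eight siblings in $\mathcal B_m$, then
$$z_{m+1}=\frac{z_m}8\sum_b\mathbf E[\chi(KY_b)]+\frac18\sum_b\mathbf E\big[(\chi(KY_b)-1)(Z_b-z_m)\big].$$
By Cauchy–Schwarz, Lemma 2.2 and (4.3), the second term is $O(|K|^3s_m|z_m|)$. In the first term we expand $\chi$ and use (2.1). We get
$$z_{m+1}=z_m\Big(1-\frac{K^2}2\sigma_m^2+O(|K|^3s_m)\Big).\tag{4.4}$$

Suppose now that (4.3), and hence (4.4), holds at all levels $j<m$. For small $K$, this gives $v_j\le K^2|z_j|^2$ and $|z_j|^2\le\frac32|z_{j+1}|^2$. By (4.2),
$$v_m\le2C_0K^4|z_m|^2\sum_{p\ge1}(3/4)^p=6C_0K^4|z_m|^2 ,$$
which closes the induction. Multiplying the identities (4.4) and using (2.5) finishes the proof. $\square$

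*Proof of Proposition 1.3.* Take $\chi(y)=e^{iy}$. Then
$$W:=e^{iKX_Q}Z_Q=8^{-n}\sum_{x\in Q}e^{iKX_x},$$
so that $\mathbf E[W]=\mathbf E[e^{iKX_0}]$. Since $X_Q$ is centered with bounded variance, the computation that gave (4.4) also gives
$$\mathbf E[W]=z_n\Big(1-\frac{K^2}2\mathbf E[X_Q^2]+O(|K|^3)\Big).$$
Lemma 4.1 and (2.5) yield the first assertion. Next, $|W-z_n|\le|Z_Q-z_n|+|KX_Q||z_n|$, so that $\mathrm{Var}(W)\le CK^2|\mathbf E[W]|^2$. The average of $e^{iKX}$ over $\mathbb T$ is the mean of the $L^3$ translates of $W$, and its variance is at most that of $W$. $\square$

## 5 The Laplace transform

For a real exponent, the weights of the cascade are unbounded and the preceding argument does not apply. We use instead a change of measure along a ray of the tree, as Lyons [16] does for branching random walks. Here the tilt also changes the law of the subtree below the ray, and we must show that these changes do not accumulate.

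Let $X$ be $\ell$-admissible. For $B\in\mathcal B_m$, let $\mathbf P_B\propto e^{\lambda X_B}\mathbf P$, and let $\Sigma'_{m,j}$ be the covariance of $Y_{B,j}$ under $\mathbf P_B$. By translation invariance, it does not depend on $B$. Put
$$d_{m,j}:=8^{j-m}\,\|\Sigma'_{m,j}-\Sigma_{m,j}\|_1 .$$

**Lemma 5.1** *There is a constant $A$ such that, for $|\lambda|\le c$ and $0\le j<m\le n$,*
$$d_{m,j}\le A|\lambda|\,s_j^2\,8^{-(m-j)/4}.$$

*Proof.* We use downward induction on $m$, and we require $A|\lambda|\le1$. The constants $C$ below do not depend on $A$. For $m=n$, the claim follows from Lemma 2.2 and (2.4), with $\xi=X_Q$ and $\Sigma=\Sigma_0=\Sigma_{n,j}$.

Assume the claim at level $m$, and let $B\in\mathcal B_m$. Its case $j=m-1$ shows that every child $b$ of $B$ satisfies
$$\mathrm{Var}_B(Y_b)\le\mathbf E[Y_b^2]+8d_{m,m-1}\le Cs_{m-1}^2 .\tag{5.1}$$
Fix $j<m-1$ and let $N:=8^{m-1-j}$. The matrix $\Sigma'_{m,j}-\Sigma_{m,j}$ has one diagonal block for each child of $B$. The trace norms of these eight blocks sum to at most the trace norm of the matrix. Hence some child $b$ satisfies
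$$\big\|\mathrm{Cov}_B(Y_{b,j})-\Sigma_{m-1,j}\big\|_1\le N\,d_{m,j}.$$
We are free to compute $\Sigma'_{m-1,j}$ at this child. The law $\mathbf P_b$ is the tilt of the log-concave law $\mathbf P_B$ by $e^{\lambda Y_b}$. By (2.4), (5.1) and Lemma 2.2,
$$d_{m-1,j}\le e^{C|\lambda|}\big(d_{m,j}+C|\lambda|s_j^2N^{-1/4}\big)\le e^{C|\lambda|}\big(8^{-1/4}A+C\big)|\lambda|s_j^2N^{-1/4}.$$
This proves the claim at level $m-1$, provided that $A$ is chosen large and then $|\lambda|$ small. $\square$

*Proof of Proposition 1.4.* The number $\Psi_m:=\ln\mathbf E[e^{\lambda X_B}]$ is the same for all $B\in\mathcal B_m$. Therefore
$$\Psi_{m-1}-\Psi_m=\ln\mathbf E_B[e^{\lambda Y_b}]$$
for each child $b$ of $B$. Expand the right-hand side by (2.3) and (5.1), and average over the eight children. The linear terms cancel, because $\sum_bY_b=0$. The average of the variances differs from $\sigma_{m-1}^2$ by at most $d_{m,m-1}$. Thus
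$$\Psi_{m-1}-\Psi_m=\frac{\lambda^2}2\sigma_{m-1}^2+O(|\lambda|^3s_{m-1}^2).$$
Also $\Psi_n=\frac{\lambda^2}2\mathbf E[X_Q^2]+O(|\lambda|^3)$ by (2.3). We sum over $m$ and use (2.5). $\square$

## 6 Proof of Theorem 1.1

We start with the variances. Proposition 1.2 gives
$$\mathbf E[h_0^2]\asymp\ln L,\qquad V(x)\asymp L^{-3}\sum_{k\ne0}|k|^{-3}(1-\cos k\cdot x).$$
The last expression is at most $C\ln(1+|x|)$, since $1-\cos k\cdot x\le2\min(1,|k||x|)$. It is at least $c$, since $|k|^{-3}\ge c$. Let $p_t$ be the heat kernel of $\Delta$ on $\mathbb T$. From $|k|^{-3}\asymp\int_0^\infty t^{1/2}e^{-t\omega(k)}dt$, we get
$$V(x)\asymp\int_0^\infty t^{1/2}\big(p_t(0,0)-p_t(0,x)\big)\,dt .$$
The integrand is nonnegative, and it is at least $c/t$ for $1\le t\le c|x|^2$. Hence $V(x)\asymp\ln(1+|x|)$.

By Proposition 1.2 again, there is a constant $\beta>0$ such that $\beta h$ is $L$-admissible and $y\mapsto\beta(h_{y+x}-h_y)$ is $(1+|x|)$-admissible.

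*Proof of (i) and (ii).* Apply Propositions 1.3 and 1.4 to these two fields. Their laws are symmetric, so their characteristic functions are real. These functions do not vanish for small $K$, hence they are positive by continuity. This gives (1.2) and its analogue for $\mathbf E[M_K]=\mathbf E[e^{iKh_0}]$. For $K_0$ small, the cubic error is at most half of the quadratic term, which proves (1.1) and the bounds on $\mathbf E[M_K]$. The bound on $\mathrm{Var}(M_K)$ is contained in Proposition 1.3.

*Proof of (iii).* Let $X:=\beta h$. For a fixed small $\lambda>0$, Proposition 1.4 gives
$$\mathbf P(\max X\ge t)\le L^3e^{-\lambda t}\,\mathbf E[e^{\lambda X_0}]\le L^Ce^{-\lambda t},$$
which is the upper bound.

For the lower bound, take $\chi=1/\cosh$ and a fixed small $K\in(0,1]$ in Section 4. Since $\sum_j\sigma_j^2\ge c\ln L-C$, Lemma 4.1 gives $\mathbf E[Z_Q]\le CL^{-c}$. By Markov's inequality, it is enough to prove the deterministic bound
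$$Z_Q\ge\exp(-C\max X).\tag{6.1}$$

For a cube $B$ with children $b$, put
$$l_B:=\ln\Big(\frac18\sum_be^{Y_b}\Big),\qquad\pi(b):=\frac18e^{Y_b-l_B},\qquad g_B:=\sum_b\pi(b)Y_b .$$
Let $y_B:=\max_b|Y_b|$. Since $\sum_bY_b=0$, we have $l_B\ge c\min(y_B,y_B^2)\ge c\ln\cosh y_B$. The relative entropy $\sum_b\pi(b)\ln(8\pi(b))$ equals $g_B-l_B$ and is nonnegative. Hence $g_B\ge l_B\ge0$, and
$$\sum_b\pi(b)\big(\ln(8\pi(b))+\ln\cosh(KY_b)\big)\le Cg_B .$$

Let $\mu$ be the law of the leaf reached by descending the tree from $Q$ with the transition probabilities $\pi$. Then
$$Z_Q=\sum_{x\in Q}\mu(x)\prod_{b\ni x,\,b\ne Q}\frac1{8\pi(b)\cosh(KY_b)} .$$
Jensen's inequality gives
$$\ln Z_Q\ge-C\sum_B\mu(B)g_B=-C\sum_{x\in Q}\mu(x)(X_x-X_Q)\ge-C(\max X-X_Q).$$
Finally $-X_Q\le7\max X$, because $X$ has sum zero and $Q$ contains at least an eighth of the sites. This proves (6.1) and the theorem. $\square$

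## A Cycles of large capacity

We work on $\mathbb Z^3$, with Euclidean balls $B(z,r)$; see [14] for the facts recalled here. For a finite set $F$, let $p_F(z)$ be the probability that the walk from $z$ hits $F$. The equilibrium measure is $e_F:=-\Delta p_F$, and $\mathrm{cap}(F)$ is its mass. We have $p_F(z)\asymp\sum_xe_F(x)/(1+|x-z|)$. Capacity is monotone and subadditive, $e_F(F')\le\mathrm{cap}(F')$, and $\mathrm{cap}\,B(z,r)\le Cr$ for $r\ge1$. For finitely supported $u$, the ground-state inequality $\mathcal E(u)\ge\sum_xu_x^2\,(-\Delta p_F)(x)/p_F(x)$ reads
$$\mathcal E(u)\ge\sum_{x\in F}e_F(x)u_x^2 .\tag{A.1}$$

We also use a lemma of Lyons, Peres and Schramm [17]. If $S$ and $S'$ are independent transient Markov chains with the same transition probabilities, then
$$\mathbf P(S'\text{ meets the loop erasure of }S)\ge2^{-8}\,\mathbf P(S'\text{ meets }S).\tag{A.2}$$
This applies to killed walks as well: send a dead particle to infinity along one of $M$ auxiliary rays, chosen uniformly, and let $M\to\infty$.

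**Lemma A.1** *There are $\epsilon,R,s_0\in(0,\infty)$ such that the following holds for $s\ge s_0$. With probability at least $\epsilon$, the simple random walk $S$ from $0$ erases a cycle of capacity at least $\epsilon s$ before time $R^3s^2$ and before leaving $B(0,Rs)$.*

*Proof.* Let $\vartheta$ be an independent time with $\mathbf P(\vartheta\ge t)=(1-s^{-2})^t$. Let $\eta$ be the loop erasure of $S[0,\vartheta]$, and $z:=S_\vartheta$ its tip.

Consider a second walk, killed in the same way and started at $y\in B(0,s)$. The number of intersections of the two killed walks has mean at least $cs$ and second moment at most $Cs^2$. They thus meet with probability at least $c$, and (A.2) gives $\mathbf E[p_\eta(y)]\ge c$. On the other hand,
$$\sum_{y\in B(0,s)}p_\eta(y)\le Cs^2\min(\mathrm{cap}(\eta),s).$$
Hence there is $c_1>0$ with $\mathbf P(\mathrm{cap}(\eta)\ge c_1s)\ge c_1$.

Choose $R_0$ so that $S[0,\vartheta]$ leaves $B(0,R_0s)$ with probability at most $c_1/4$. Choose $\delta'$ so that $\mathrm{cap}\,B(0,\delta's)\le c_1s/2$. The reversed walk $S_{\vartheta-t}-z$ is a killed simple random walk. It returns to $B(0,\delta s)$ after leaving $B(0,\delta's)$ with probability at most $C\delta/\delta'$, which is at most $c_1/4$ for a suitable $\delta>0$. If there is no such return, $\eta$ stays in $B(z,\delta's)$ after its first entrance into $B(z,\delta s)$.

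Let $\eta'$ be the part of $\eta$ before this entrance. With probability at least $c_1/2$, we have
$$S[0,\vartheta]\subset B(0,R_0s),\qquad\mathrm{cap}(\eta')\ge c_1s/2,\qquad\mathrm{dist}(z,\eta')\ge\delta s .$$
On this event $p_{\eta'}(z)\ge c_2$ for some $c_2>0$. Let $\eta''$ be the shortest terminal segment of $\eta'$ of capacity at least $\epsilon s$. For large $s$, its capacity is at most $2\epsilon s$. Thus $p_{\eta''}(z)\le C\epsilon/\delta\le c_2/2$ if $\epsilon$ is small.

With conditional probability at least $c_2/2$, the walk after time $\vartheta$ therefore hits $\eta'$, and does so first outside $\eta''$. Up to that moment $\eta'$ remains the initial part of the loop erasure. At that moment, the walk erases a cycle that contains $\eta''$.

Finally, the walk returns to $B(0,R_0s)$ after leaving $B(0,Rs)$ with probability at most $CR_0/R$. It stays in $B(0,Rs)$ up to time $R^3s^2$ with probability at most $C/R$. Taking $R$ large, and decreasing $\epsilon$ if necessary, proves the lemma. $\square$

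## References

[1] Bacher, R., de la Harpe, P. and Nagnibeda, T. (1997). The lattice of integral flows and the lattice of integral cuts on a finite graph. *Bull. Soc. Math. France* **125**.

[2] Backman, S., Baker, M. and Yuen, C. H. (2019). Geometric bijections for regular matroids, zonotopes, and Ehrhart theory. *Forum Math. Sigma* **7**.

[3] Borell, C. (1974). Convex measures on locally convex spaces. *Ark. Mat.* **12**.

[4] Dario, P., Harel, M. and Peled, R. (2023). Random-field random surfaces. *Probab. Theory Related Fields* **186**.

[5] Dembin, B., Elboim, D., Hadas, D. and Peled, R. (2024). Minimal surfaces in random environment. Preprint.

[6] Derrida, B., Evans, M. R. and Speer, E. R. (1993). Mean field theory of directed polymers with random complex weights. *Comm. Math. Phys.* **156**.

[7] Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* **23**.

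[8] Fedorenko, A. A., Le Doussal, P. and Wiese, K. J. (2014). Non-Gaussian effects and multifractality in the Bragg glass. *EPL* **105**.

[9] Garban, C. and Sepúlveda, A. (2024). Statistical reconstruction of the GFF and KT transition. *J. Eur. Math. Soc.* **26**.

[10] Giamarchi, T. and Le Doussal, P. (1995). Elastic theory of flux lattices in the presence of weak disorder. *Phys. Rev. B* **52**.

[11] Kahane, J.-P. and Peyrière, J. (1976). Sur certaines martingales de Benoit Mandelbrot. *Adv. Math.* **22**.

[12] Korshunov, S. E. (1993). Replica symmetry breaking in vortex glasses. *Phys. Rev. B* **48**.

[13] Larkin, A. I. (1970). Effect of inhomogeneities on the structure of the mixed state of superconductors. *Sov. Phys. JETP* **31**.

[14] Lawler, G. F. and Limic, V. (2010). *Random Walk: A Modern Introduction.* Cambridge University Press.

[15] Lee, Y. T. and Vempala, S. S. (2024). Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing. *Ann. of Math.* **199**.

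[16] Lyons, R. (1997). A simple path to Biggins' martingale convergence for branching random walk. In *Classical and Modern Branching Processes.* Springer.

[17] Lyons, R., Peres, Y. and Schramm, O. (2003). Markov chain intersections and the loop-erased walk. *Ann. Inst. H. Poincaré Probab. Statist.* **39**.

[18] McNamara, D., Middleton, A. A. and Zeng, C. (1999). Simulation of the zero-temperature behavior of a three-dimensional elastic medium. *Phys. Rev. B* **60**.

[19] Nattermann, T. (1990). Scaling approach to pinning: charge density waves and giant flux creep in superconductors. *Phys. Rev. Lett.* **64**.

[20] Qian, M.-P. and Qian, M. (1982). Circulation for recurrent Markov chains. *Z. Wahrsch. Verw. Gebiete* **59**.

[21] Shephard, G. C. (1974). Combinatorial properties of associated zonotopes. *Canad. J. Math.* **26**.

[22] Toner, J. and DiVincenzo, D. P. (1990). Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder. *Phys. Rev. B* **41**.

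[23] Villain, J. and Fernandez, J. F. (1984). Harmonic system in a random field. *Z. Phys. B* **54**.

[24] Wiese, K. J. and Fedorenko, A. A. (2019). Depinning transition of charge-density waves: mapping onto $O(n)$ symmetric $\phi^4$ theory with $n\to-2$ and loop-erased random walks. *Phys. Rev. Lett.* **123**.
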